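\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal{T}}

\title{The Stretch of Dynamic Vertex Sparsifiers:\\ Upper and Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study how well distances can be approximated in an $n$-vertex graph under edge insertions and deletions when each update may take time $n^{\eps}$. We obtain:
\begin{itemize}
\item a deterministic vertex sparsifier for a dynamic terminal set $A$ with stretch $(1/\eps)^{O(1/\eps)}$, size $|A|n^{\eps}$ and worst-case update time $n^{\eps}$, where all three factors can be made $e^{O(\sqrt{\log n\log\log n})}$ at once,
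\item a deterministic distance oracle with the same trade-off and polylogarithmic query time, and
\item a reduction showing that combinatorial algorithms for either problem need stretch $2^{\Omega(1/\eps)}$, unless the combinatorial Boolean matrix multiplication conjecture fails.
\end{itemize}
The previous deterministic bounds were $e^{O(\log^{20/21}m\log\log m)}$, by Kyng, Meierhans and Probst Gutenberg, and stretch $2^{\mathrm{poly}(1/\eps)}$, by Haeupler, Long and Saranurak. The exponents in our upper and lower bounds differ by a factor $O(\log(1/\eps))$.
\end{abstract}

\section{Introduction}

A vertex sparsifier for distances replaces a graph $G$ by a graph $H$ whose size is close to that of a terminal set $A$ and in which distances between terminals are approximately correct. Maintaining such a graph under updates is a basic step in dynamic shortest path data structures and, through them, in fast flow algorithms.

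Kyng, Meierhans and Probst Gutenberg \cite{KMP24} gave a deterministic algorithm whose stretch, size overhead and worst-case update time on $m$-edge graphs are all $e^{O(\log^{20/21}m\log\log m)}$. Independently, Haeupler, Long and Saranurak \cite{HLS24} obtained stretch $2^{\mathrm{poly}(1/\eps)}$ with update time $n^\eps$, for $\eps\ge 1/\log^c n$ and a small constant $c>0$. Their update time is worst-case for distance oracles and amortized for a single explicit sparsifier. Our main theorem improves on the bounds of both papers.

\begin{theorem}\label{thm:main}
Let $G=(V,E,l)$ be an $n$-vertex $m$-edge graph with lengths in $[1,L]$, $L\geq 2$, let $A$ be an initially empty terminal set, and let $2\le k\le\sqrt{\log n/\log\log n}$ be an integer. For some $\alpha=k^{O(k)}$ and $\gamma=n^{O(1/k)}$, there is a deterministic algorithm that, under insertions and deletions of edges and terminals, explicitly maintains a graph $H$ with at most $|A|\gamma\log L$ vertices and edges such that
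\[
\dist_G(u,v)\le\dist_H(u,v)\le\alpha\cdot\dist_G(u,v)\qquad\text{for all }u,v\in A.
\]
Initialization takes time $(m+1)\gamma\log L$, and every update takes worst-case time $\gamma\log L$. For the largest admissible $k$, both $\alpha$ and $\gamma$ are $e^{O(\sqrt{\log n\log\log n})}$.
\end{theorem}

One would like to have stretch $2k-1$ with update time $O(n^{1/k})$, in analogy with static distance oracles \cite{TZ05}. This is stated as an overarching goal in \cite{HLS24}. Our second result is evidence that the goal cannot be reached, and that the stretch must be exponential in $k$.

\begin{theorem}\label{thm:lower}
Given an $n$-vertex graph $F$ and an integer $t\ge2$, one can generate in time $2^{O(t)}n^{3-1/t}$ a sequence of edge insertions, edge deletions and distance queries on an initially empty unweighted graph with $2^{O(t)}n^{3-1/t}$ vertices, with the following property. Any answers to the queries with stretch at most $2^t/3$ determine whether $F$ contains a triangle.
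\end{theorem}

We do not close the gap between $2^{\Omega(k)}$ and $2^{O(k\log k)}$. Also, $H$ contains auxiliary vertices that are not in $G$, and we do not provide the low-congestion embedding of $H$ into $G$ that \cite{KMP24} construct in addition to their main theorem.

\subsection{Roadmap}

Section~\ref{sec:pieces} constructs a decomposition that is robust to deletions. Section~\ref{sec:step} uses it to shrink a dynamic graph once, and Section~\ref{sec:hierarchy} iterates this step to prove Theorem~\ref{thm:main}. Section~\ref{sec:lower} proves Theorem~\ref{thm:lower} and can be read on its own.

\subsection{Applications}

\paragraph{Application \#1: Dynamic Distance Oracles.} The data structure behind Theorem~\ref{thm:main} also answers distance queries quickly.

\begin{theorem}\label{thm:oracle}
With the initialization and worst-case update time of Theorem~\ref{thm:main}, one can deterministically answer distance queries between any two vertices with stretch $k^{O(k)}$ in time $O(k\log^2n\log L)$.
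\end{theorem}

The oracle of \cite{HLS24} has faster queries and also reports paths. Our improvement is in the trade-off between stretch and update time.

\paragraph{Application \#2: Limits of Combinatorial Algorithms.} The combinatorial Boolean matrix multiplication (BMM) conjecture is equivalent to the statement that no combinatorial algorithm detects triangles in time $O(n^{3-\delta})$ for a constant $\delta>0$ \cite{VW18}. As usual, ``combinatorial'' is an informal term that excludes fast matrix multiplication. Our algorithms and our reduction are combinatorial. The fastest known combinatorial triangle detection algorithm takes time $n^3/2^{\Omega(\sqrt{\log n})}$ \cite{CLW26}.

\begin{corollary}\label{cor:lower}
Consider combinatorial fully-dynamic distance oracles for unweighted graphs. They may be randomized and assume an oblivious adversary, and initialization on the empty graph counts as $n$ operations.
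\begin{enumerate}
\item Under the combinatorial BMM conjecture, an oracle with amortized update and query time $O(n^\eps)$, for constant $\eps$, has stretch greater than $2^t/3$ for every integer $2\le t<1/(3\eps)$. In particular, stretch $2k-1$ with time $O(n^{1/k})$ is impossible for every $k\ge25$.
\item An oracle whose stretch and amortized time per operation are both $2^{o(\sqrt{\log n})}$ gives combinatorial triangle detection in time $n^3/2^{\omega(\sqrt{\log n})}$.
\end{enumerate}
Both statements also hold for vertex sparsifiers, with the size overhead in place of the query time.
\end{corollary}

\subsection{Related Work}

Stretch $(1/\eps)^{O(1/\eps)}$ with update time $n^\eps$ was known for graphs undergoing only insertions \cite{CGHPS20}, and for fully-dynamic graphs with randomization, an oblivious adversary and amortized time \cite{FGNS23}. A simpler deterministic oracle with $m^{o(1)}$ stretch and amortized time appears in \cite{KMZ24}. Earlier lower bounds on the stretch for time $n^\eps$ were linear in $1/\eps$ \cite{ABF23}. They rest on the 3SUM hypothesis, which has since been refuted \cite{AW26}.

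We build on several known ideas. Repeated size reduction with periodic rebuilding follows \cite{CGHPS20,KMP24}, and the choice of a scale for each vertex by the size of its neighborhood follows \cite{TZ05,ASZ20}. Restoring an edge when its detour is destroyed comes from the dynamic spanner of \cite{CKLPPS22}. Section~\ref{sec:pieces} is a router decomposition in the spirit of \cite{HLS24,CP25}, computed by a cut-matching game \cite{KRV09} of the short-path kind developed in \cite{Chu23,HHG25}. Worst-case pruning of routers was studied in \cite{HR25}. Our lower bound starts from the standard gap between distances $2$ and $4$ \cite{DHZ00} and composes it with itself.

\subsection{Overview}

\paragraph{High-Level Strategy.} We shrink the graph $O(k)$ times, each time by a factor of about $r\approx n^{1/k}$. A step groups vertices into small trees, which costs stretch $k^{O(1)}$, and then sparsifies the edges between trees. For the latter, we split these edges into pieces that keep a low diameter under deletions and replace each piece by a star around a new vertex, a \emph{hub}. The diameter of a piece can be as large as $k^{O(k)}$. Paying this in every step would give stretch $k^{O(k^2)}$.

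\paragraph{Paying Only for What Is Merged.} We keep the diameters of pieces out of the edge lengths and record them separately. Every edge has an \emph{anchor}, a nearby vertex or hub, and the \emph{rank} of the anchor bounds how much the edge understates the true distance. A piece that merges about $r^j$ anchors has diameter $k^{O(j+1)}$, and its hub has rank $j+1$ higher than these anchors. The sum of $r^{\text{rank}}$ over all vertices and hubs then grows by only $r^{O(1)}$ per step. Hence no rank exceeds $O(k)$, and the losses of all steps together are $k^{O(k)}$.

\paragraph{Controlling the Recourse.} One deletion may remove $r^{O(1)}$ edges from the pieces, and this factor must not be multiplied across steps. We therefore attach a hub only to a few \emph{centers}, each supported by many edges of the piece. A deletion then causes few deletions in the next graph. It may cause many insertions, but insertions never cause deletions, so their cost is paid only once.

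\paragraph{The Lower Bound.} In the standard reduction, the ends of an edge are at distance $2$ if it lies in a triangle and at least $4$ otherwise. We replace every edge of this gadget by a gadget that tests whether that edge lies in a triangle. All three edges of a triangle pass the test, so $t$ levels give a gap of about $2^t$. Updates let us reuse each inner gadget for many outer ones, which keeps the total work subcubic.

\section{Preliminaries}

\paragraph{Standard Definitions.} Graphs are undirected, and logarithms are to base $2$. The input graph is simple, since only the shortest of several parallel edges matters. Auxiliary graphs may have parallel edges. We write $B(v,D)$ for the closed ball of radius $D$ around $v$. The \emph{depth} of a rooted tree is the largest length of a path from its root, and the \emph{size} of a graph is its number of vertices and edges. Sets and maps are stored in balanced search trees.

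\paragraph{Parameters.} In Sections~\ref{sec:pieces}--\ref{sec:hierarchy} we fix
\[
\lambda=\lceil n^{1/k^2}\rceil,\qquad r=\lambda^k .
\]
Then $\lambda\ge\log n\ge k$ and $n^{1/k}\le r\le n^{2/k}$. Thus polylogarithmic factors are $\lambda^{O(1)}$, both $k^{O(k)}$ and $\lambda^{O(k)}$ are $r^{O(1)}$, and $r^{O(k)}=n^{O(1)}$. All hidden constants are absolute, and $n$ is assumed to be sufficiently large.

\paragraph{Covers, Matchings and Cups.} We use three known tools. The two lemmas are proved in Appendix~\ref{app} for completeness.

\begin{lemma}[Sparse covers, see \cite{ABCP98}]\label{lem:cover}
There are $\sigma=O(k^2)$ and $\tau=O(\lambda\log n)$ such that the following holds. Given $D>0$ and a graph of size $x=n^{O(1)}$ with positive lengths, one can compute in time $x\lambda^{O(1)}$ a family of subtrees of diameter at most $\sigma D$, such that every vertex $v$ lies in at most $\tau$ trees and is assigned a tree $T(v)$ containing $B(v,D)$.
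\end{lemma}

\begin{theorem}[\cite{BHHT25}]\label{thm:greedy}
Suppose the edges of an $N$-vertex graph are partitioned into matchings $M_1,M_2,\dots$, and the ends of every edge of $M_i$ are more than $2k$ hops apart in $M_1\cup\dots\cup M_{i-1}$. Then the graph has $O(kN^{1+1/k})$ edges.
\end{theorem}

\begin{lemma}[Cup game, see \cite{DS87,LO88}]\label{lem:cup}
Start with $M$ empty cups. In each round, at most $x$ units of water are distributed among the cups and then a fullest cup is discarded. After every round, each remaining cup holds at most $x\ln(M+1)$ units.
\end{lemma}

\paragraph{Greedy Paths.} We set $h=2k\sigma$. Consider an unweighted graph with some sources and sinks. We will repeatedly take a shortest path from an unused source to an unused sink, provided it has at most $h$ edges, and possibly delete edges in between, until no such path is left. An Even--Shiloach tree \cite{ES81} rooted at the unused sources does this in total time $O(h)$ times the size of the instance.

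\section{Robust Pieces via Single-Commodity Routing}\label{sec:pieces}

A \emph{triple} consists of three distinct vertices, one of which is its \emph{anchor}. Distances in a set of triples are hop distances in the graph that has a triangle for each triple. This section proves the following theorem. Its key feature is that the diameter of a piece is governed by a number of anchors, however many triples share them.

\begin{theorem}\label{thm:pieces}
For some $R=r^{O(1)}$, there is a deterministic algorithm that, given a set $E$ of $n^{O(1)}$ triples with $s$ distinct anchors, partitions $E$ in time $R|E|$ into \emph{pieces} $P$ with integer \emph{heights} $j(P)\ge0$ such that:
\begin{enumerate}
\item every vertex occurs in at most $R$ pieces, and $\sum_P r^{j(P)}\le Rs$;
\item triples can then be deleted from $E$ one at a time. A deletion takes worst-case time $R$ and marks at most $R$ triples as \emph{pruned}. Every deleted triple is pruned. At all times, the anchors of any two unpruned triples in a piece of height $j$ are at distance at most $2jh^{j+2}$ in the current set $E$.
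\end{enumerate}
\end{theorem}

\subsection{Routing Many Commodities}

Consider $N=n^{O(1)}$ \emph{tokens}, distributed over the leaves of a complete $r$-ary tree of depth $q=O(k)$. The tokens below a node at depth $i$ form a \emph{block} of depth $i$. A \emph{request} of depth $i$ specifies disjoint sets $X_B,Y_B\subseteq B$ of equal size for every block $B$ of depth $i$. An \emph{answer} is a matching between $X_B$ and $Y_B$ for every $B$, and its \emph{deficiency} is the number of unmatched tokens in $\bigcup_BX_B$. A \emph{supplier} of depth $i$ with \emph{tolerance} $\delta$ answers every request of depth $i$ with deficiency at most $\delta N$. We regard the pairs it returns as new edges.

\begin{lemma}\label{lem:route}
For some $\delta=r^{-O(1)}$, one request of depth $q$ can be answered with deficiency at most $N/r$ using $r^{O(1)}$ calls to a supplier of depth $0$ with tolerance $\delta$, and $Nr^{O(1)}$ additional time. Every matched pair comes with a walk of at most $h^q$ supplied edges that joins it, and no supplied edge is used twice.
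\end{lemma}

The proof needs a way to turn many far pairs into two far sets.

\begin{claim}\label{clm:far}
Given $p\geq1$ disjoint pairs of vertices in an unweighted graph of size $x=n^{O(1)}$, each pair at distance more than $h$, one can find in time $x\lambda^{O(1)}$ two sets of their vertices, of equal size at least $p/(4\tau)$, at distance more than $2k$ from each other.
\end{claim}
\begin{proof}
Let $Z$ be the set of the $2p$ given vertices, and apply Lemma~\ref{lem:cover} with $D=2k$. The trees have diameter at most $h$, so each contains at most $p$ vertices of $Z$. Let $Z_T=\{v\in Z:T(v)=T\}$, and call $T$ \emph{good} if $|T\cap Z|\le2\tau|Z_T|$. As $\sum_T|T\cap Z|\le2p\tau$, the sets $Z_T$ of the other trees have total size at most $p$. So the good trees contain at least $p$ vertices of $Z$.

Pick good trees until they together contain at least $p/2$ vertices of $Z$. They then contain at most $3p/2$. Let $X$ be the union of their sets $Z_T$, and let $Y$ consist of the vertices of $Z$ in none of them. Then $|X|\ge p/(4\tau)$ and $|Y|\ge p/2$, and no ball $B(v,2k)$ with $v\in X$ meets $Y$. Truncate the larger set.
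\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:route}]
Put $\delta_q=1/r$ and $\delta_{i-1}=\delta_i/(8\tau)$, so that $\delta_0=r^{-O(1)}$. We build a supplier of depth $i$ with tolerance $\delta_i$ from one of depth $i-1$ with tolerance $\delta_{i-1}$. It keeps a graph $W_i$ on the tokens, initially empty and retained between requests, whose edges lie inside blocks of depth $i-1$. To answer a request, it repeats two steps.
\begin{enumerate}
\item For each block $B$ of depth $i$, greedily find paths of at most $h$ edges in $W_i$ between unmatched tokens of $X_B$ and of $Y_B$. Match the ends of each path and delete its edges from $W_i$. If afterwards the deficiency is at most $\delta_iN$, return.
\item Pair up the unmatched tokens of $X_B$ and $Y_B$ arbitrarily, for every $B$. Each pair is at distance more than $h$ in $W_i$. In each block of depth $i-1$, apply Claim~\ref{clm:far} to the pairs inside it. Send the resulting sets as one request to the supplier of depth $i-1$, and add the answer to $W_i$.
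\end{enumerate}
The request in Step~2 asks for more than $\delta_iN/(4\tau)=2\delta_{i-1}N$ pairs, so at least $\delta_{i-1}N$ edges are added. They form a matching whose pairs were more than $2k$ hops apart in $W_i$. Deleting edges preserves the hypothesis of Theorem~\ref{thm:greedy}, so $W_i$ always has $O(kN^{1+1/k})=Nr^{O(1)}$ edges.

Let $e_i$ be the number of pairs matched so far at depth $i$. Then $e_q\le N$ and $e_{i-1}\le he_i+|E(W_i)|$. Since $h^q=r^{O(1)}$, all $e_i$ are $Nr^{O(1)}$. Hence the supplier of depth $i-1$ is called at most $e_{i-1}/(\delta_{i-1}N)=r^{O(1)}$ times, and there are $r^{O(1)}$ iterations at each depth. An iteration takes time $Nr^{O(1)}$, because the part of $W_i$ inside a block of depth $i-1$ is searched once for each of its $r$ children. Expanding the paths recursively gives the walks.
\end{proof}

\subsection{The Algorithm}

We call the following recursive procedure on $E$. It uses a threshold $\eta=r^{O(1)}$ that is fixed in the analysis.

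\paragraph{Splitting a Set of Triples.} Let $E_0\ne\emptyset$ be the input, with $s_0$ anchors. Start with $E'=E_0$ and $F=\emptyset$, and give every triple load $0$. Repeat the following. Apply Lemma~\ref{lem:cover} with $D=1$ to the graph of $E'$, and group the triples of $E'$ by the tree assigned to their anchor. If some group $K$ has at least $|E_0|/r$ triples, make an \emph{attempt} on $K$. Otherwise, recurse on every nonempty set among the groups and $F$, and stop.

\paragraph{An Attempt.} Let $w=\lceil|K|/(2s_0)\rceil$. Form as many disjoint \emph{bundles} as possible, each consisting of $w$ triples of $K$ with a common anchor. At most $s_0(w-1)<|K|/2$ triples are left over, and there are at most $|K|/w\le 2s_0$ bundles. Keep $r^j$ bundles, with $j$ as large as possible. Then
\begin{equation}\label{eq:bundles}
r^j\le2s_0\qquad\text{and}\qquad |E_0|/(2r^2)\le wr^j\le|E_0|.
\end{equation}
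Name the bundles by the strings in $[r]^j$. For every string $z_0\dots z_j\in[r]^{j+1}$ create a \emph{commodity}. It has $w$ source tokens at the anchor of the bundle $z_0\dots z_{j-1}$ and $w$ sink tokens at the anchor of the bundle $z_1\dots z_j$. There are $N=2wr^{j+1}$ tokens, and $2rw$ of them belong to each bundle. Run Lemma~\ref{lem:route} with $q=j+1$, with the commodities as leaves, on the request to match sources to sinks.

The supplier of depth $0$ matches tokens greedily along paths of at most $h$ edges in $E'$. Each path adds $1$ to the load of the triples it uses, and a triple whose load reaches $\eta$ moves from $E'$ to $F$. If the deficiency of an answer exceeds $\delta N$, the attempt \emph{fails} and is abandoned. Loads are kept from one attempt to the next.

\paragraph{Creating a Piece.} Suppose the attempt does not fail. Give each commodity $w$ \emph{slots} and fill them with the walks found for it. Each walk has at most $h^{j+2}$ edges, and at most $N/r=2wr^j$ slots stay empty. A slot is \emph{bad} if it is empty or its walk uses a deleted triple.

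Starting from a bundle, perform $j$ random steps. A step appends a uniformly random digit to the current string, uses a uniformly random slot of the resulting commodity, and drops the first digit. The final bundle is uniformly distributed. The \emph{damage} of a triple in a bundle is the expected number of bad slots used from that bundle. The triples of damage at most $1/8$ form a new piece of height $j$, and we remove them from $E'$ and $F$.

\subsection{Analysis}

\begin{claim}\label{clm:damage}
A bad slot contributes $j/r$ to the total damage. Every piece created from $E_0$ has at least $|E_0|/(4r^2)$ triples.
\end{claim}
\begin{proof}
Fix a slot of the commodity $z_0\dots z_j$ and a step $1\le i\le j$. The slot can be used in step $i$ only from the $r^{i-1}$ bundles whose names end in $z_0\dots z_{j-i}$, and from each of them with probability $r^{-i}/w$. These bundles contain $wr^{i-1}$ triples, so each step contributes $1/r$.

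The initial total damage is therefore at most $2wr^j\cdot j/r$. By Markov's inequality, at most a fraction $16j/r\le1/2$ of the $wr^j$ triples have damage above $1/8$. Now use \eqref{eq:bundles}.
\end{proof}

\begin{claim}\label{clm:attempts}
A call makes $r^{O(1)}$ attempts, regardless of $\eta$. For a suitable $\eta=r^{O(1)}$, it ends with $|F|\le|E_0|/r$.
\end{claim}
\begin{proof}
At most $4r^2$ attempts succeed, by Claim~\ref{clm:damage}. Let $\Phi\le|E_0|^2$ count the ordered pairs of triples of $E_0$ whose anchors are within distance $h$ in $E'$. It never increases. When an attempt starts, all anchors of $K$ are within distance $\sigma\le h$. When it fails, there are two sets of more than $\delta N$ tokens whose locations are more than $h$ apart. Each set meets at least $\delta N/(2rw)=\delta r^j$ bundles, which hold at least $\delta|E_0|/(2r^2)$ triples by \eqref{eq:bundles}. So $\Phi$ has dropped by at least $(\delta|E_0|/(2r^2))^2$, and at most $(2r^2/\delta)^2$ attempts fail.

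An attempt makes $r^{O(1)}$ requests of depth $0$, and each adds at most $hN\le2hr|E_0|$ load. Thus the total load is at most $|E_0|r^{c}$ for a constant $c$ that does not depend on $\eta$. Take $\eta=r^{c+1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pieces}]
The recursive calls receive disjoint sets of size at most $|E_0|/r$. So the recursion has depth $O(k)$ and takes time $|E|r^{O(1)}$. The tree assigned to the anchor of a triple contains the whole triple. Hence a vertex occurs in at most $\tau+1$ children of a call, and in $(\tau+1)^{O(k)}=r^{O(1)}$ calls overall. Each call creates at most $4r^2$ pieces, and they satisfy $r^j\le2s_0$. This proves the first property.

A triple takes part in $O(k)$ calls and has load at most $\eta$ in each. Its deletion therefore turns $O(k\eta)$ slots bad, and we keep a list of these slots for every triple. In each piece we play the cup game, with the triples as cups and the damage added after creation as water. A new bad slot adds at most $j/r\le1$ units. We pour this water in $\lceil8\ln(|E|+1)\rceil$ equal portions, one per round, and prune every discarded triple. We also mark the deleted triple as pruned. By Lemma~\ref{lem:cup}, every unpruned triple has damage at most $1/8+1/8$.

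From the bundle of an unpruned triple, at least $3/4$ of all bundles can thus be reached through $j$ slots that are not bad. Any two such triples reach a common bundle, so their anchors are at distance at most $2jh^{j+2}$.

Finally, sort the triples by the reversed names of their bundles. By the proof of Claim~\ref{clm:damage}, a bad slot adds a constant to each of $j$ intervals. A segment tree supports these additions, and finding a maximum, in time $O(\log n)$ each.
\end{proof}

\section{One Step of Size Reduction}\label{sec:step}

We fix $\kappa=Ch^2=k^{O(1)}$ for a large constant $C$. The graphs in our hierarchy live on a set $U\supseteq V$ of \emph{points}. The points in $V$ have rank $\rk(v)=0$. The others are called \emph{hubs} and have positive integer ranks. The \emph{mass} of $U$ is $\mu(U)=\sum_{u\in U}r^{\rk(u)}$.

\begin{definition}
An \emph{anchored graph} over $U$ is a graph on $U$ with positive integer lengths in which every edge $e$ has a fixed \emph{anchor} $a(e)\in U$. A \emph{placement} is a map $\phi:U\to V$ that is the identity on $V$. It is \emph{valid} for the anchored graph if every edge $e=uv$ satisfies
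\begin{equation}\label{eq:valid}
\dist_G(\phi(u),\phi(a(e)))+\dist_G(\phi(a(e)),\phi(v))\le\kappa^{\rk(a(e))}\,l(e).
\end{equation}
\end{definition}

Placements appear only in the analysis and may change over time. If $\phi$ is valid for $H$ and all ranks are at most $\rho$, then
\begin{equation}\label{eq:sound}
\dist_G(\phi(u),\phi(v))\le\kappa^\rho\dist_H(u,v).
\end{equation}
The \emph{anchor of a walk} is an anchor of highest rank among its edges. By the triangle inequality, \eqref{eq:valid} also holds for every walk, with its ends, length and anchor.

\begin{theorem}\label{thm:step}
There are $\beta=\lambda^{O(1)}$ and $Q=r^{O(1)}$ for which the following holds. Let $H$ be a dynamic anchored graph over $U$ with initially $m\le n^2$ edges, ranks at most $\log^2n$ and lengths at most $\ell\le2^{\log^2n}$, and let $A\subseteq V$ be a dynamic terminal set. After preprocessing in time $(m+|A|+1)Q$, a deterministic algorithm fixes a point set $U'\supseteq U$ with $\mu(U')\le Q\mu(U)$. It maintains an anchored graph $H'$ over $U'$ with lengths at most $Q\ell$, and a set of \emph{touched} points containing $A$, such that:
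\begin{enumerate}
\item every placement valid for the current $H$ extends to one valid for the current $H'$;
\item $\dist_{H'}(u,v)\le\kappa\dist_H(u,v)$ for all touched $u,v$;
\item initially $H'$ has at most $m/r+\beta|A|$ edges;
\item each update takes worst-case time $Q$. If we \emph{charge} $Q$ for an edge deletion and $1$ for an edge insertion or terminal update, then an update of charge $x$ causes updates to $(H',A)$ of total charge at most $\beta x$.
\end{enumerate}
\end{theorem}

\subsection{The Algorithm}

The construction uses a size parameter $\theta=r^{O(1)}$, fixed in the analysis. Replace each point $v$ of initial degree $\deg(v)>0$ by a path of $\deg(v)$ copies joined by edges of length $0$, and attach each edge to its own copies. The resulting graph $\hat H$ has maximum degree $3$. Edges inserted later are attached to a designated copy of each point. We work in $\hat H$. Whenever we add an edge to $H'$, we identify the copies of each point and omit loops.

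\paragraph{Local Trees.} Let $D_0=0$ and $D_i=2^{i-1}$ for $i\geq1$, up to the first scale that exceeds the total length of $H$. For each $i\ge1$, compute a cover of $H$ for $D_i$ by Lemma~\ref{lem:cover}, and lift its trees to $\hat H$ by including all copies. For $i=0$, use the paths of copies. Let $T_i(v)\supseteq B(v,D_i)$ be the tree assigned to $v$ at scale $i$. Trees of different scales are regarded as different. Call a tree \emph{big} if it has at least $\theta$ vertices, and \emph{small} otherwise.

Let $i(v)$ be the least $i$ for which $T_i(v)$ is big, if there is one. In that case put $S(v)=T_{i(v)-1}(v)$, or $S(v)=\{v\}$ if $i(v)=0$. For each distinct tree $S$ that arises in this way, choose one $v$ with $S(v)=S$ and \emph{hang} $S$ on $T_{i(v)}(v)$ at $v$. A vertex of a big tree gets weight $1$ plus the number of vertices of the tree hung there. This weight is at most $\theta$.

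Traverse each big tree bottom-up, cutting off a subtree as soon as its remaining weight reaches $\theta$. All parts have weight less than $4\theta$, and all but one have weight at least $\theta$. For each part, take a shortest path tree of the union of the part and the trees hung on it. These are the \emph{main trees}. The main tree $M(v)$ that received $S(v)$ has depth at most $3\sigma D_{i(v)}$. Let $\cT$ consist of all main trees and all small cover trees, the latter rooted arbitrarily.

\paragraph{Touching and Exposing.} Split every tree of $\cT$ into heavy paths \cite{ST83}, and call the dyadic intervals of these paths \emph{segments}. Each edge lies in $O(\log n)$ segments of the tree, and each path to the root is a concatenation of $O(\log^2n)$ segments. We use two operations, neither of which adds an edge that is already present.
\begin{itemize}
\item To \emph{touch} a vertex, consider its path to the root in every tree of $\cT$ that contains it. For each segment of these paths that has no deleted edge, add to $H'$ a \emph{shortcut} with the ends, length and anchor of the segment. A point is touched if one of its copies is.
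\item To \emph{expose} an edge of $\hat H$ that has not been deleted, add it to $H'$ and touch both its ends.
\end{itemize}
Initially we touch all terminals and the roots of all main trees.

\paragraph{The Graph of Main Trees.} We define a simple graph $\Gamma$ on the main trees. For distinct main trees $T,T'$, consider all walks that go from the root of $T$ along $T$ to a vertex $x$, cross an edge $xy$ of $\hat H$, and go along $T'$ to its root. If such walks exist and a shortest one has positive length, add the edge $TT'$ with the length and anchor of that walk. Its \emph{witness} is $xy$. To expose an edge of $\Gamma$ means to expose its witness.

The \emph{class} $(D,\rho)$, for a power of two $D$, consists of the edges of $\Gamma$ with length in $(D/2,D]$ and an anchor of rank $\rho$. There are $\lambda^{O(1)}$ classes. We view an edge of $\Gamma$ as the triple of its two ends and its anchor, and apply Theorem~\ref{thm:pieces} to each class.

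\paragraph{Centers and Links.} Let $d=\theta^{2/3}$. We process the pieces one after another. For a piece $P$ of class $(D,\rho)$, viewed as a subgraph of $\Gamma$, we do the following.
\begin{enumerate}
\item Expose and remove all edges incident to centers of earlier pieces. Then, while some vertex has degree less than $d$, expose its edges and remove it. Let $P'$ be what remains.
\item Choose a maximal set of \emph{centers} in $P'$ that are pairwise at least $3$ hops apart. Expose the edges of a breadth-first forest of $P'$ grown from the centers. Its paths to the centers have at most two edges.
\item Create a hub $z_P$ of rank $\rho+j(P)+1$. For every center $c$, add to $H'$ a \emph{link} from the root of $c$ to $z_P$, with length $D$ and anchor $z_P$.
\end{enumerate}
A main tree is a center at most once. The \emph{support} of the link at $c$ is the set of edges of $P'$ incident to a neighbor of $c$ in $P'$. It has at least $d^2/2$ edges. Centers of $P'$ have disjoint neighborhoods, so an edge lies in at most two supports.

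\paragraph{Processing Updates.} We touch every new terminal and expose every new edge. Removing a terminal requires no action. A deleted edge $e$ is removed from $H'$ if it is there. If $e$ was an initial edge, we continue as follows.
\begin{enumerate}
\item Remove all shortcuts whose segment contains $e$.
\item Every unbroken tree of $\cT$ that contains an end of $e$ \emph{breaks}. Touch all its vertices and expose all initial edges incident to them. If it is a main tree, remove its link, if any, and delete its edges in $\Gamma$ from the data structures of Theorem~\ref{thm:pieces}.
\item Play one round of a cup game whose cups are the initial links. Each newly pruned edge pours $2/d^2$ units into every link whose support contains it. Remove the discarded link from $H'$ if it is still there.
\item For every main tree that just broke or lost its link, expose all edges of the initial graph $\Gamma$ that have an end within two hops of it.
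\end{enumerate}

\subsection{Analysis}

\begin{claim}\label{clm:trees}
Every tree of $\cT$ has at most $4\theta$ vertices, every vertex lies in $\lambda^{O(1)}$ trees, and there are at most $\lambda^{O(1)}m/\theta$ main trees. Every simple path $\pi$ in the initial graph $\hat H$ satisfies one of the following:
\begin{enumerate}
\item its vertices lie in one tree of $\cT$ of depth at most $2\sigma l(\pi)$;
\item its vertex sequence splits into intervals that lie in main trees $M_1,\dots,M_q$, whose depths sum to at most $12\sigma l(\pi)$.
\end{enumerate}
\end{claim}
\begin{proof}
There are $\lambda^{O(1)}$ scales, and each small tree is hung at most once. This bounds the overlap, and it shows that the big trees have total weight $\lambda^{O(1)}m$. A big tree of weight $x\ge\theta$ has at most $2x/\theta$ parts, which bounds the number of main trees.

Let $i$ be least with $D_i\ge l(\pi)$, so $D_i\le2l(\pi)$. If $T_i(v)$ is small for some $v\in\pi$, the first case holds. Otherwise $i(v)\le i$ for all $v\in\pi$. Repeatedly take the first vertex $v$ not yet covered and the longest interval starting at $v$ that stays in $S(v)$, and use the tree $M(v)$. Suppose this is not the last interval and $i(v)\ge1$. Then the interval together with the next edge leaves $B(v,D_{i(v)-1})$. As lengths are integers, it has length at least $D_{i(v)}/2$. Since $D_0=0$, the scales $D_{i(v)}$ of all intervals but the last sum to at most $2l(\pi)$. The last scale is at most $D_i\le2l(\pi)$. Multiplying by $3\sigma$ gives the second case.
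\end{proof}

By Claim~\ref{clm:trees}, touching or exposing adds $\lambda^{O(1)}$ edges to $H'$. Moreover, $\Gamma$ has $\lambda^{O(1)}m$ edges and maximum degree $\Delta\le\lambda^{O(1)}\theta$. The bound on the number of edges does not depend on $\theta$, and hence neither does $R$.

\begin{claim}\label{clm:theta}
For a suitable $\theta=r^{O(1)}$, the graph $H'$ initially has at most $m/r+\lambda^{O(1)}|A|$ edges, and every link present in $H'$ has an unpruned edge in its support.
\end{claim}
\begin{proof}
Let $y=\sum_P|V(P)|\le\lambda^{O(1)}Rm/\theta$, where $V(P)$ is the set of main trees in $P$. There are at most $y/d$ centers, as their neighborhoods within a piece are disjoint. Preprocessing exposes at most $\Delta y/d$ edges at earlier centers, $dy$ edges at vertices of low degree, and $y$ forest edges. Together with the links and the touched roots, this puts $\lambda^{O(1)}Rm/\theta^{1/3}$ edges into $H'$.

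A deletion breaks $\lambda^{O(1)}$ trees and therefore prunes at most $\lambda^{O(1)}\Delta R$ edges. The water poured in one round is thus $\lambda^{O(1)}\Delta R/d^2\le\lambda^{O(1)}R/\theta^{1/3}$. Choose $\theta=(rR)^3\lambda^{O(1)}$ so that the first bound is at most $m/r$ and the second at most $1/r$. By Lemma~\ref{lem:cup}, the cup of every remaining link then holds less than one unit. If its whole support were pruned, it would hold at least one unit.
\end{proof}

If both ends of an edge of $\Gamma$ are unbroken, then its walk still exists in $\hat H$. We use this fact in the next two claims.

\begin{claim}\label{clm:valid}
Every placement $\phi$ valid for $H$ extends to one valid for $H'$.
\end{claim}
\begin{proof}
Exposed edges and shortcuts are walks in the current graph $H$, so they satisfy \eqref{eq:valid}. Consider a piece $P$ of class $(D,\rho)$ and height $j$. Let $\phi$ map a main tree to the image of its root. Every undeleted triple of the class has two unbroken ends. By \eqref{eq:valid} for its walk, the images of its three vertices are pairwise within distance $\kappa^\rho D$ in $G$.

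Set $\phi(z_P)=\phi(a(g))$ for an unpruned edge $g\in P$. If there is none, then $P$ has no links left and any value will do. Consider a present link at a center $c$, which is therefore unbroken. Its support contains an unpruned edge $f$, incident to a neighbor $T$ of $c$. As $f$ is undeleted, $T$ is unbroken, and so the edge $cT$ is undeleted too. We go from $c$ to $T$, then to $a(f)$, and then to $a(g)$ using Theorem~\ref{thm:pieces}. This gives
\[
\dist_G(\phi(c),\phi(z_P))\le(2+2jh^{j+2})\,\kappa^\rho D\le\kappa^{\rho+j+1}D,
\]
which is \eqref{eq:valid} for the link.
\end{proof}

\begin{claim}\label{clm:stretch}
For touched points $u,v$, we have $\dist_{H'}(u,v)\le\kappa\dist_H(u,v)$.
\end{claim}
\begin{proof}
First consider an edge $TT'$ of $\Gamma$ with unbroken ends. We show that the roots of $T$ and $T'$ are within distance $12\,l(TT')$ in $H'$. If the edge is exposed, then its witness and the shortcuts give distance at most $l(TT')$. Otherwise it belongs to some $P'$, say of class $(D,\rho)$. No tree within two hops of $T$ or $T'$ has broken or lost its link, as this would have exposed $TT'$. So we can follow at most two exposed forest edges from $T$ to a center, then two links, and then at most two exposed forest edges to $T'$. The total length is at most $6D\le12\,l(TT')$.

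Now take a shortest path in the current $\hat H$ between touched copies of $u$ and $v$. Its exposed edges are in $H'$. Let $\pi$ be a maximal subpath of unexposed edges. Its ends are touched, its edges are initial, and none of its vertices lies in a broken tree. Apply Claim~\ref{clm:trees}. All trees it provides meet $\pi$ and are therefore unbroken.

In the first case, shortcuts join the ends of $\pi$ through the root with length at most $4\sigma l(\pi)$. In the second case, shortcuts join the ends of $\pi$ to the roots of $M_1$ and $M_q$. The roots of $M_i$ and $M_{i+1}$ are copies of the same point, or they are joined in $\Gamma$. In the latter case, the length of that edge is at most the sum of the two depths and the length of the edge of $\pi$ between the two intervals. By the first paragraph, the total length is $O(\sigma)\,l(\pi)\le\kappa\,l(\pi)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:step}]
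The first three properties are Claims~\ref{clm:valid}, \ref{clm:stretch} and~\ref{clm:theta}. Lengths grow by a factor $O(\theta)$. If a class $(D,\rho)$ has $s$ anchors, then its hubs have mass
\[
\sum_Pr^{\rho+j(P)+1}\le rR\cdot sr^\rho\le rR\,\mu(U).
\]
Summing over the classes gives $\mu(U')\le r^{O(1)}\mu(U)$.

An edge insertion or terminal update causes $\lambda^{O(1)}$ insertions and no deletion. A deletion removes $\lambda^{O(1)}$ edges from $H'$, namely the edge itself, the shortcuts through it, the links of broken trees and one further link. It causes $\lambda^{O(1)}(\theta+\Delta^3)=r^{O(1)}$ insertions. Preprocessing takes time $(m+|A|+1)r^{O(1)}$, and each update takes time $r^{O(1)}$. Choose $Q$ to dominate all of these factors $r^{O(1)}$. A deletion then causes charge at most $\lambda^{O(1)}Q+Q$, which gives the last property.
\end{proof}

\section{The Sparsifier Hierarchy}\label{sec:hierarchy}

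We first assume that $G$ has integer lengths in $[1,n]$ and that $|A|\le b$ for a known $b\geq 1$. We make $G$ an anchored graph over $V$ by anchoring each edge at one of its ends. The identity placement is then valid. The initial edges of $G$ are treated as insertions.

\subsection{Maintaining a Vertex Sparsifier}

\paragraph{The Algorithm.} Let
\[
m_0=n^2,\qquad c_0=2Q,\qquad m_{t+1}=8m_t/r,\qquad c_{t+1}=6\beta c_t,
\]
and let $\Lambda$ be the first $t$ with $m_t<r\beta c_tb$. Since $r\ge64$ and $r^{k}\ge n$, we have $\Lambda\le4k$. Hence all $c_t$ are $r^{O(1)}$, and $3^\Lambda m_\Lambda\le bZ$ for an integer $Z=r^{O(1)}$ that does not depend on $b$.

A \emph{structure of depth $t$} starts with an empty anchored graph and no terminals. In each \emph{step} it receives a batch of updates of charge at most $c_t$, and its graph never has more than $m_t$ edges. It maintains an output graph with at most $3^{\Lambda-t}m_\Lambda$ edges. Each update of the input is one step of the structure of depth $0$. A structure of depth $\Lambda$ outputs its own graph.

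For $t<\Lambda$, the steps are grouped into \emph{periods} of $p=\lfloor m_t/(r\beta c_t)\rfloor\ge b$ steps. The structure has six \emph{workers}, each with its own copy of the input and its own queue of pending batches. A worker cycles through the following six periods, and the workers are staggered so that one is in each.
\begin{enumerate}
\item Freeze the copy and run the preprocessing of Theorem~\ref{thm:step} on it, spread evenly over the period.
\item Create a structure of depth $t+1$, the \emph{child}. Insert the initial graph $H'$ and the terminals into it, spread evenly over the period.
\item Process three pending batches per step, and pass the resulting updates to the child as one batch. At the end of this period the worker is up to date.
\item[4--6.] Process one batch per step in the same way, and \emph{display} as many edges of the child's current output as a cap allows. The cap starts at $0$ and rises by $Z$ per step in period~4, stays at $pZ$ in period~5, and falls by $Z$ per step in period~6. Then discard the child.
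\end{enumerate}
The output of the structure is the union of the displayed edges. A new structure starts in the state it would have after running on empty batches, which takes time $2^{O(k)}$ to set up.

\begin{claim}\label{clm:schedule}
Every child receives a legal input, and a step of the structure of depth $0$ takes worst-case time $r^{O(1)}$. All ranks are at most some $\rho^*=O(k)$.
\end{claim}
\begin{proof}
We have $\beta b\le m_t/r$ and $m_t/(2r)\le p\beta c_t\le m_t/r$. A worker processes $6p$ batches per cycle. So $H'$ always has at most $m_t/r+\beta b+6p\beta c_t\le m_{t+1}$ edges. Period~2 makes at most $3m_t/r\le pc_{t+1}$ updates of charge $1$, and later batches have charge at most $3\beta c_t$. Thus the child's input is legal.

At depth $t$, the mass is at most $nQ^t=r^{O(k)}$, so all ranks are $O(k)$. Lengths are at most $nQ^t=n^{O(1)}$. In particular, the hypotheses of Theorem~\ref{thm:step} hold at every depth.

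Per step, a worker spends time $(m_t+b+1)Q/p=r^{O(1)}$ on preprocessing and $O(c_tQ)=r^{O(1)}$ on updates. If the output of a child changes by at most $x$ edges per step, then the output of its parent changes by $O(x+Z)$ edges. There are $2^{O(k)}=r^{O(1)}$ structures at any time, so the total time per step is $r^{O(1)}$.
\end{proof}

\begin{claim}\label{clm:output}
After every step, the output $H^*$ at depth $0$ has at most $bZ$ edges. It satisfies $\dist_G(u,v)\le\kappa^{\rho^*}\dist_{H^*}(u,v)$ for all $u,v\in V$, and $\dist_{H^*}(u,v)\le\kappa^\Lambda\dist_G(u,v)$ for all $u,v\in A$.
\end{claim}
\begin{proof}
Only three workers of each structure display edges, which gives the size bound. These workers are up to date, and different workers create different hubs. Applying the first property of Theorem~\ref{thm:step} from the top down therefore gives a single placement that is valid for $H^*$. Now use \eqref{eq:sound}.

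A worker in period~5 displays the whole output of its child, because $pZ\ge bZ$. Following these workers from depth $0$ gives a chain of current graphs $G=H_0,H_1,\dots,H_\Lambda\subseteq H^*$. Each link of the chain stretches distances between terminals by at most $\kappa$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Multiplying the lengths of $H^*$ by $\kappa^{\rho^*}$ gives a sparsifier of stretch $\kappa^{\rho^*+\Lambda}=k^{O(k)}$. It remains to remove the two assumptions. In both cases we take a union of graphs with disjoint sets of hubs. None of them underestimates a distance between vertices of $V$, so neither does the union.

To remove the bound on $|A|$, run one copy for each $b=1,2,4,\dots,2^{\lceil\log n\rceil}$. Give it a subset of $\min\{b,|A|\}$ terminals, which can be maintained with two terminal updates per step. From each copy, display as many edges as the cap $2|A|Z$ allows. If $A\neq\emptyset$, the copy with $|A|\le b<2|A|$ has all terminals and is displayed completely. An update changes each cap by at most $2Z$.

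For general lengths, let $G_i$, for $0\le i\le\lceil\log L\rceil$, consist of the edges of length at most $2^i$, with lengths rounded up to multiples of $2^i/n$. After scaling, $G_i$ has integer lengths in $[1,n]$. Its distances are at least those of $G$. A shortest path of $G$ whose longest edge has length in $(2^{i-1},2^i]$ grows in $G_i$ by at most $2^i$, and hence by a factor of at most $3$. We take the union of the sparsifiers of all $G_i$, with the terminals and the ends of edges as its vertices. Finally, $r^{O(1)}=n^{O(1/k)}$.
\end{proof}

\subsection{Answering Distance Queries}

We let every small tree store one of its touched vertices, if it has any. Lengths in the hierarchy are $n^{O(1)}$, so each instance of Theorem~\ref{thm:step} has $O(\log n)$ scales.

\begin{claim}\label{clm:pivot}
Let $u\ne v$ be points of $H$, with $u$ untouched. In time $O(\log^2n)$, one can either certify that $\dist_H(u,v)=\infty$, or find a point $u'$ that is touched or equal to $v$, and a number $x$ with $\dist_H(u,u')\le x\le12\sigma\dist_H(u,v)$.
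\end{claim}
\begin{proof}
If $u$ had no initial edges, it is still isolated. Otherwise, identify $u$ and $v$ with their designated copies. Find the least $i$ such that $T_i(u)$ is big, contains a touched vertex, or contains $v$. For every smaller scale $i'$, the tree $T_{i'}(u)$ is small and has no touched vertex. So no update has been incident to it, and it contains the current ball $B(u,D_{i'})$ but not $v$. Hence $\dist_H(u,v)\ge D_i/2$. If no such $i$ exists, the same argument gives $\dist_H(u,v)=\infty$.

If $T_i(u)$ is big, then $i=i(u)$, and we let $u'$ be the root of $M(u)$, which is touched. Otherwise we take $u'$ in $T_i(u)$. In both cases the tree is unbroken, because $u$ is untouched. So we can take $x=6\sigma D_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oracle}]
Run the hierarchy with $b=1$ and no terminals. The structures of depth $\Lambda$ have $r^{O(1)}$ edges, and we recompute all their distances after every step. A query follows the chain $H_0,\dots,H_\Lambda$ from Claim~\ref{clm:output}.

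At depth $t<\Lambda$, we apply Claim~\ref{clm:pivot} to $u$ if it is untouched, and replace $u$ by $u'$. We then do the same for $v$. We stop as soon as $u=v$ or the distance is certified to be infinite. Otherwise both points are touched, and we continue in $H_{t+1}$. At depth $\Lambda$ we look up the distance. The answer is $\kappa^{\rho^*}$ times the sum of all numbers found.

One placement is valid for the whole chain, so by \eqref{eq:sound} the answer is at least the distance in $G$. At each depth, the numbers found and the distance of the new pair are at most $O(\sigma^2\kappa)$ times the distance of the old pair. The stretch is therefore $k^{O(k)}$. For general lengths, query every $G_i$ and return the minimum.
\end{proof}

\section{A Lower Bound via Nested Triangle Gadgets}\label{sec:lower}

We now prove Theorem~\ref{thm:lower}. Let $N=\lceil n^{1/t}\rceil$, so that $N^t\le2^tn$. By taking three copies of the vertex set and adding isolated vertices, we may assume that $F$ is tripartite and that each of its parts $V_1,V_2,V_3$ is a copy of $[N]^t$. A \emph{line in direction $i$} is a set of $N$ vertices of one part that agree in all coordinates except the $i$-th.

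\subsection{The Construction}

\paragraph{Boxes.} A \emph{type} of level $j$ is a sequence $(s_t,s_{t-1},\dots,s_j)$ in $\{1,2,3\}$ with $s_t=2$ and no two consecutive entries equal. A type prescribes a direction for each part. The type of level $t$ prescribes $t$ for all three parts. Appending $s_{j-1}$ keeps the direction of the part $V_{s_{j-1}}$ and changes the other two directions to $j-1$. So all directions at level $j$ are at least $j$.

A \emph{box} of level $j$ consists of a type of level $j$ and one line from each part, in the prescribed directions. There are $2^{t-j}N^{3(t-1)}$ such boxes. The line in $V_{s_j}$ is the \emph{middle} line, and the other two are \emph{outer} lines. The first $j-1$ coordinates are constant on each line, and together they form the \emph{prefix} of the box, an element of $[N]^{3(j-1)}$. The \emph{arcs} of a box are the at most $2N^2$ edges of $F$ between its middle line and its outer lines.

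Let $xy$ be an arc of a box of level $j\ge2$, and let $V_s$ be the part containing neither $x$ nor $y$. The \emph{child} for this arc is the following box of level $j-1$. Its type is obtained by appending $s$. Its middle line is the parent's line in $V_s$, and its outer lines are the lines through $x$ and $y$ in direction $j-1$. The child's prefix is the parent's prefix without coordinate $j-1$.

\begin{claim}\label{clm:inject}
Among the boxes of level $j$ with a given prefix, distinct pairs of a box and an arc have distinct children.
\end{claim}
\begin{proof}
The child determines the parent's type and its line in $V_s$. The given prefix determines coordinate $j-1$ of $x$ and of $y$, which identifies them on the child's outer lines. These two vertices and the type determine the other two lines of the parent.
\end{proof}

\paragraph{The Dynamic Graph.} Every box has its own copies of its $3N$ vertices, called \emph{ports}. \emph{Activating} a box of level $1$ inserts its arcs as edges between its ports. Activating a box of a higher level inserts two edges for each arc $xy$. They join its ports $x$ and $y$ to the ports $x$ and $y$ of the child for that arc.

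The operations are generated by a recursive procedure $\textsc{Run}(j,\pi)$, started with $j=1$ and the empty prefix.
\begin{enumerate}
\item Activate all boxes of level $j$ with prefix $\pi$.
\item If $j<t$, call $\textsc{Run}(j+1,\pi')$ for each of the $N^3$ extensions $\pi'$ of $\pi$. If $j=t$, exactly one box was activated. For every edge $xy$ of $F$ between its outer lines, query the distance between its ports $x$ and $y$.
\item Delete the edges inserted in Step~1.
\end{enumerate}
Every box is activated once and accounts for $O(N^2)$ operations and vertices. In total there are $O(2^tN^{3t-1})=2^{O(t)}n^{3-1/t}$ of each.

\subsection{Analysis}

Fix the time of a query. The children of every active box are active. By Claim~\ref{clm:inject}, the active boxes form a forest. Let $G_B$ be the graph induced by the ports of an active box $B$ and its descendants. If $B$ has an active parent, then $G_B$ is attached to the rest of the graph by exactly two edges. Otherwise it is not attached at all.

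\begin{claim}\label{clm:gap}
Let $B$ be an active box of level $j$, and let $xy$ be an edge of $F$ between its outer lines. If $x$ and $y$ have a common neighbor on the middle line, then their ports are at distance at most $3\cdot2^j-4$ in $G_B$. If $F$ is triangle-free, they are at distance at least $4^j$.
\end{claim}
\begin{proof}
We use induction on $j$. Let $z$ be a common neighbor on the middle line. For $j=1$, the distance is $2$. For $j>1$, the child for the arc $xz$ has $y$ on its middle line, and the child for the arc $zy$ has $x$ on its middle line. So the hypothesis applies to both, and the distance is at most $2(3\cdot2^{j-1}-4+2)=3\cdot2^j-4$.

Now let $F$ be triangle-free. A simple path from $x$ to $y$ in $G_B$ that enters the graph of a child must leave it through the other attaching edge. It therefore traces a path of arcs of $B$ from $x$ to $y$. Every arc has exactly one end on the middle line, so the number of arcs is even. It is not $2$, as this would give a triangle, so it is at least $4$. For $j=1$ we are done. For $j>1$, each arc is an edge of $F$ between the outer lines of its child, and crossing that child takes at least $4^{j-1}$ edges.
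\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Every triangle of $F$ lies in a box of level $t$. If there is a triangle, then by Claim~\ref{clm:gap} some answer is at most $(2^t/3)(3\cdot2^t-4)<4^t$. If there is none, every answer is at least $4^t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:lower}]
The sequence of operations does not depend on the answers, so an oblivious adversary suffices. For constant $t$, the dynamic graph has $O(n^3)$ vertices. An oracle as in the first statement with stretch at most $2^t/3$ thus detects triangles in time $O(n^{3-1/t+3\eps})$, which is truly subcubic if $t<1/(3\eps)$. For $\eps=1/k$ and $k\ge25$, the choice $t=\lceil k/3\rceil-1$ gives $2^t/3\ge2k-1$.

For the second statement, let $g=2^{o(\sqrt{\log n})}$, with $g\geq2$, bound the stretch and the time per operation on $n^3$ vertices. Take $t=\lceil\log(3g)\rceil=o(\sqrt{\log n})$. The dynamic graph has at most $n^3$ vertices, and the total time is $g\,2^{O(t)}n^{3-1/t}=n^3/2^{\omega(\sqrt{\log n})}$.

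A vertex sparsifier answers a query by adding the two vertices as terminals, running Dijkstra's algorithm on $H$, and removing them again. The extra logarithmic factor affects neither statement.
\end{proof}

\appendix
\section{Missing Proofs}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:cover}]
Let $J$ be the given graph and let $\vol(X)=\sum_{v\in X}(1+\deg_J(v))$. We proceed in phases. A phase starts with $J'=J$ and with the set $Y$ of all vertices that have no assigned tree yet. While $Y\ne\emptyset$, pick $v\in Y$ and let $B_i$ be the ball of radius $iD$ around $v$ in $J'$. Find the least even $i\ge0$ with
\[
|B_{i+2}\cap Y|\le\lambda|B_i\cap Y|\qquad\text{and}\qquad\vol(B_{i+2})\le\lambda\vol(B_i).
\]
Each condition fails $O(\log_\lambda n)$ times, so $i=O(k^2)$. Output a shortest path tree of $B_{i+1}$ and assign it to the vertices of $B_i\cap Y$. Delete $B_{i+1}$ from $J'$, and remove $B_{i+2}$ from $Y$.

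By induction, the ball of radius $D$ in $J$ around any $u\in Y$ is contained in $J'$. Indeed, this ball misses $B_{i+1}$ if $u\notin B_{i+2}$. If $u\in B_i$, the ball lies inside $B_{i+1}$, as required. The trees of one phase are disjoint, and a phase assigns trees to at least a $1/\lambda$ fraction of the vertices that lack one. So there are $O(\lambda\log n)$ phases. Exploring $B_{i+2}$ takes time $O(\lambda\vol(B_i)\log n)$, which we charge to the deleted vertices.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:cup}]
Add infinitely many cups that stay empty and are never discarded. Let $a_i$ be the average content of the $i$ fullest cups. After pouring, the $i+1$ fullest cups have average at most $a_{i+1}+x/(i+1)$. Discarding the fullest of them does not raise the average of the others. So the new value of $a_i$ is at most $a_{i+1}+x/(i+1)$. There are at most $M$ rounds, and hence $a_1\le x\sum_{i=2}^{M+1}1/i\le x\ln(M+1)$.
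\end{proof}

\end{document}
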